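\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

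\title[Bounded solutions of Schr\"odinger equations]
{On the uniqueness of bounded solutions of semilinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider solutions of $i\partial_tu+\Delta u=V(t,x)u+F(u)$ on $\R^n$, $n\ge2$, for which $u$ and the complex potential $V$ are bounded in the H\"older space $C^s$ but need not decay. We prove that uniqueness holds for this class of equations if and only if $s>s_n=(3-2\sqrt2)(n-1)/2$. For the cubic equation without potential, focusing or defocusing, uniqueness fails at $s=s_n-5/6$ whenever this number is positive.
\end{abstract}

\section{Introduction}

In this article $n\ge1$ is the space dimension, and
\[
\gamma=\frac{n-1}{2},\qquad s_n=(3-2\sqrt2)\,\gamma .
\]

We study the equation
\begin{equation}\label{eq}
i\partial_tu+\Delta u=V(t,x)u+F(u),\qquad (t,x)\in[0,T]\times\R^n,
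\end{equation}
where $V$ is complex-valued and $F:\C\to\C$ is smooth in the real sense. The solutions are bounded and satisfy no other condition at spatial infinity. Constant and quasi-periodic data are typical examples. We ask how much regularity forces such a solution to be determined by its initial value. This is the problem of unconditional uniqueness, in the sense of Kato \cite{Kato}, for non-decaying solutions. The difficulty is that a wave of frequency $N$ has speed comparable to $N$, so that a disturbance might arrive from infinity in no time.

We use the following class of solutions.

\begin{defn}
For $s>0$, let $C^s=B^s_{\infty,\infty}(\R^n)$ be the H\"older--Zygmund space. A \emph{$C^s$-solution} of \eqref{eq} is a weak-$*$ continuous map $u:[0,T]\to L^\infty(\R^n)$ that is bounded in $C^s$ and satisfies \eqref{eq} in the sense of distributions.
\end{defn}

We first recall what is known on the line. For the Korteweg--de Vries equation no regularity is needed.

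\begin{thmA}[{Chapouto--Killip--Vi\c{s}an \cite[Theorem 1.2]{CKV}}]
Two bounded, weak-$*$ continuous solutions of the KdV equation on $\R$ that agree at one time agree at all times.
\end{thmA}

The cubic Schr\"odinger equation with bounded data was studied by Dodson, Soffer and Spencer \cite{DSS}. Global solutions were recently constructed by Kotani, Wang, Xu and Zhang \cite{KWXZ} and by Klaus \cite{Klaus}. A weighted energy estimate gives the following.

\begin{thmB}[{\cite[Lemma 38]{KWXZ}}]
Let $n=1$, $V=0$ and $F(u)=\pm|u|^2u$. Classical solutions of \eqref{eq} for which $u$ and $\partial_xu$ are bounded are determined by their initial values.
\end{thmB}

In higher dimensions, uniqueness for odd power nonlinearities is known in the modulation space $M^{\infty,1}$; see B\'enyi--Okoudjou \cite{BO}. This covers $C^s$-solutions for $s>n$. The weighted energy method, combined with interpolation, appears to stop at $s>n/2$. In the opposite direction, Christ \cite{Christ} and Peng \cite{Peng} constructed non-unique solutions of the periodic cubic equation, but these are unbounded and very rough. To our knowledge, the published literature gives neither the optimal exponent for $n\ge2$ nor a non-unique $C^s$-solution.

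Our first result determines the optimal exponent for the class \eqref{eq}.

\begin{thm}\label{main}
\begin{enumerate}
\item Let $n\ge1$, $s>s_n$ and $V\in L^\infty([0,T];C^s)$. Then two $C^s$-solutions of \eqref{eq} with the same initial value coincide.
\item Let $n\ge2$, $0<s\le s_n$ and $F=0$. Then there are $V\in L^\infty([0,1];C^s)$ and a nonzero $C^s$-solution $u$ of \eqref{eq} on $[0,1]$ with $u(0)=0$.
\end{enumerate}
\end{thm}

Our second result shows that, in every dimension, the exponent in (1) cannot be lowered by more than $5/6$ for the cubic equation itself. Note that $s_n>5/6$ exactly when $n\ge11$.

\begin{thm}\label{cubic}
Let $n\ge11$, $s=s_n-5/6$ and $\mu=\pm1$. Then the equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u=\mu|u|^2u
\end{equation}
has a solution $u\in C([0,1];C^s)$ with $u(0)=1$ that differs from $e^{-i\mu t}$.
\end{thm}

\begin{rem}
(1) We have $s_2\approx0.086$ and $s_3\approx0.172$. Solutions of \eqref{nls} that are bounded together with their spatial gradient are unique for $n\le12$ and are not unique for $n\ge23$.

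(2) The following heuristic explains the number $s_n$. A wave of frequency $N$ can keep amplitude $N^{-s}$ on a ball of radius $M$ for a unit time after starting with amplitude $N^{-s}(M/N)^\gamma$ on a ball of radius $N$. In that dispersed state it can be generated by a product of two factors of higher frequency $N_+$, provided that $N_+^{-2s}\ge N^{-s}(M/N)^\gamma$. If $N=M^\theta$ and $N_+=N^\theta$, the condition is $2s\theta^2-(s+\gamma)\theta+\gamma\le0$. It has a solution $\theta>1$ exactly when $s\le s_n$.

(3) We do not determine the exact threshold for \eqref{nls}, and we give no counterexample for \eqref{nls} when $n\le10$. We also do not know whether $V$ in Theorem \ref{main} (2) can be taken real.

(4) Cancelling an error by the mean of a quadratic term of higher frequency is the basic step of convex integration \cite{DS}. Cascades from infinite frequency were used by Christ \cite{Christ} and by Coiculescu and Palasek \cite{CP}. The gain of integrability by randomization goes back to Paley and Zygmund; see \cite{BT} for its use in dispersive equations. Our constructions combine these ideas with focusing.
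\end{rem}

Section \ref{linear} contains estimates for the linear flow. Theorem \ref{main} (1) is proved in Section \ref{unique}. In Section \ref{sharp} we construct the examples of Theorem \ref{main} (2) and Theorem \ref{cubic}. A lemma on Gaussian polynomials is proved in the Appendix.

\begin{notation}
We write $D=-i\nabla$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $B(y,R)$ for the ball with center $y$ and radius $R$. Fix a smooth radial function $\varphi$ that equals $1$ for $|\xi|\le1$ and vanishes for $|\xi|\ge2$. For dyadic $N$ put $P_N=\varphi(D/N)$ and $\Delta_N=P_N-P_{N/2}$. Then
\[
\|f\|_{B^s_{p,\infty}}=\|P_1f\|_{L^p}+\sup_{N\ge2}N^s\|\Delta_Nf\|_{L^p}.
\]
For $s>0$, the space $C^s$ is an algebra, is stable under composition with smooth functions, and acts on $B^s_{2,\infty}$ by multiplication; see \cite[Chapter 2]{BCD}. The \emph{bandwidth} of a function is the radius of the smallest closed ball centered at $0$ that contains its spatial Fourier support.
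\end{notation}

\section{Estimates for the linear flow}\label{linear}

For $\mu\in\{0,1,-1\}$, let
\[
Lv=i\partial_tv+\Delta v-\mu(v+\bar v),
\]
and let $S(t)$ be the real-linear group that solves $Lv=0$. On the pair $(\operatorname{Re}v,\operatorname{Im}v)$ it acts as a matrix Fourier multiplier with a smooth symbol, which is bounded uniformly for $|t|\le1$. The solution of $Lv=G$, $v(0)=0$ is
\[
\cI G(t)=\int_0^tS(t-t')\big(-iG(t')\big)\,dt'.
\]
Put $\omega(\xi)=(|\xi|^4+2\mu|\xi|^2)^{1/2}$ and $\beta(\xi)=-\mu/(\omega(\xi)+|\xi|^2+\mu)$. These are $|\xi|^2$ and $0$ when $\mu=0$. For $\mu=\pm1$ we use them only for large $\xi$. A direct computation gives the classical Bogoliubov diagonalization
\begin{equation}\label{bog}
L\big(Y+\beta(D)\bar Y\big)=H-\beta(D)\bar H,\qquad H=(i\partial_t-\omega(D))Y.
\end{equation}

Fix a real, radial, nonzero $\phi\in C_0^\infty$ supported in $\{1/2\le|\xi|\le2\}$. Let $K_t$ be the convolution kernel of $N^{-n/2}e^{-it\omega(D)}\phi(D/N)$, so that $\|K_t\|_{L^2}$ is a positive constant.

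\begin{lem}\label{kernel}
Let $N\ge2$, and let $N$ be large if $\mu\ne0$. Put $r_t=N^{-1}+N|t|$. Then, for all $j$, $y$ and $R$,
\begin{align}
&|K_t(x)|\le C_j\,r_t^{-n/2}(1+|x|/r_t)^{-j},\label{k1}\\
&|K_t(x)|\le C_jN^{n/2}(N|x|)^{-j}\quad\text{if }|x|\ge8N|t|,\label{k2}\\
&\|e^{-it\omega(D)}\phi(D/N)f\|_{L^2(\R\times B(y,R))}\lesssim(R/N)^{1/2}\|f\|_{L^2}.\label{kato}
\end{align}
The kernel $\beta(D)K_t$ also satisfies \eqref{k1} and \eqref{k2}.
\end{lem}

\begin{proof}
On the support of $\phi$ we have $N^{-2}\omega(N\xi)\to|\xi|^2$ in $C^\infty$. Integration by parts gives \eqref{k2}, and stationary phase gives $|K_t|\lesssim r_t^{-n/2}$. Together they imply \eqref{k1}. The same proof applies to $\beta(D)K_t$.

Inequality \eqref{kato} is the usual local smoothing estimate \cite{CS}. Cut the annulus into boundedly many pieces, on each of which some $\partial_l\omega$ has a fixed sign and size comparable to $N$. Plancherel's theorem in $t$ and the variables other than $x_l$ bounds the $L^2$ norm on each hyperplane $x_l=\text{const}$ by $CN^{-1/2}\|f\|_{L^2}$. Then integrate in $x_l$.
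\end{proof}

For $0<T\le1$ and $R\ge1$ we set
\[
\|G\|_{(R)}=\sup_y\|G\|_{L^2([0,T]\times B(y,R))}.
\]
The operators $P_N$ are uniformly bounded in these norms. In the next lemma we apply an $L^2$ estimate within the distance of propagation and use kernel decay beyond it. Kato, Miyachi, Shida and Tomita \cite[Section 3.3]{KMST} use this splitting to obtain local $L^2$ bounds for bounded data.

\begin{lem}\label{local}
Let $\mu=0$, let $G$ be bounded, and let $1\le R\le N$ be dyadic with $N\ge2$. Then
\[
\|\cI P_RG\|_{(R)}\lesssim T^{1/2}\|G\|_{(R)},\qquad
\|\cI\Delta_NG\|_{(R)}\lesssim T^{1/2}(R/N)^{1/2}\|G\|_{(N)}.
\]
\end{lem}

\begin{proof}
Fix $y$ and write $G=G^0+G^1$, where $G^0=G\mathbf 1_{B(y,20N)}$. By Minkowski's inequality and \eqref{kato}, the norm of $\cI\Delta_NG^0$ in $L^2([0,T]\times B(y,R))$ is at most
\[
C(R/N)^{1/2}\|G^0\|_{L^1_tL^2_x}\lesssim T^{1/2}(R/N)^{1/2}\|G\|_{(N)}.
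\]
Cover the complement of $B(y,20N)$ by balls of radius $N$. Then \eqref{k2} and the Cauchy--Schwarz inequality give $|\cI\Delta_NG^1|\le C_jT^{1/2}N^{-j}\|G\|_{(N)}$ on $[0,T]\times B(y,R)$, for every $j$. This proves the second estimate.

For the first estimate take $N=R$ and use Plancherel's theorem in place of \eqref{kato}. The kernel of $e^{it\Delta}P_R$ has the same decay for $|x|\ge8R$.
\end{proof}

\section{Proof of Theorem \ref{main} (1)}\label{unique}

\subsection{Reduction of the proof}
Let $w$ be the difference of the two solutions. By the fundamental theorem of calculus,
\[
i\partial_tw+\Delta w=G,\qquad G=Aw+B\bar w,
\]
where $A$, $B$ and $w$ are bounded in $C^s$, and $w(0)=0$. It is enough to prove that $w=0$ on some interval $[0,T]$. Indeed, the set of $t$ such that $w$ vanishes on $[0,t]$ is closed by weak-$*$ continuity, and the argument can be restarted at its right endpoint.

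Testing the equation against free Schwartz waves gives $P_Nw=\cI P_NG$, with $\mu=0$. For dyadic $R\ge1$ define
\[
\Phi(R)=R^{-1/2}\|P_RG\|_{(R)}.
\]
Since $G$ is bounded, $\Phi(R)\lesssim R^\gamma$. We shall prove that
\begin{equation}\label{rec}
\Phi(R)\le C_0T^{1/2}\Phi(16R)+C_0\sum_{N\ge16R}N^{-s}\min\big\{N^{-s}R^\gamma,\ T^{1/2}\Phi(2N)\big\},
\end{equation}
where $N$ is dyadic and $C_0$ does not depend on $T\le1$. We then show that \eqref{rec} forces $\Phi=0$ for small $T$. This gives $G=0$ and hence $w=0$.

\subsection{Proof of \eqref{rec}}
Write $w=P_{8R}w+\sum_{N\ge16R}\Delta_Nw$. If $N\ge16R$, then $P_R(P_{N/8}A\cdot\Delta_Nw)=0$, while $\|A-P_{N/8}A\|_{L^\infty}\lesssim N^{-s}$. The same holds for $B$ and $\bar w$. Therefore
\[
\|P_RG\|_{(R)}\lesssim\|P_{8R}w\|_{(R)}+\sum_{N\ge16R}N^{-s}\|\Delta_Nw\|_{(R)}.
\]
Since $P_{8R}=P_{8R}P_{16R}$ and $\Delta_N=\Delta_NP_{2N}$, Lemma \ref{local} gives
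\[
\|P_{8R}w\|_{(R)}\lesssim T^{1/2}R^{1/2}\Phi(16R),\qquad
\|\Delta_Nw\|_{(R)}\lesssim T^{1/2}R^{1/2}\Phi(2N).
\]
The $C^s$ bound for $w$ also gives $\|\Delta_Nw\|_{(R)}\lesssim N^{-s}R^{n/2}$. These estimates imply \eqref{rec}.

\subsection{The iteration}
Choose $T$ so that $C_0T^{1/2}16^\gamma\le1/2$. Call $\alpha\ge0$ \emph{admissible} if $\Phi(R)=O(R^\alpha)$, and let $\alpha_0\le\gamma$ be the infimum of the admissible numbers.

Suppose that $\alpha>s$ is admissible. The sum in \eqref{rec} is dominated by two geometric series that meet at $N=R^{\gamma/(\alpha+s)}$. Hence
\[
\Phi(R)\le C_0T^{1/2}\Phi(16R)+C_\alpha R^{\alpha'},\qquad \alpha'=\gamma\,\frac{\alpha-s}{\alpha+s}\le\gamma.
\]
Iterating this inequality and using $\Phi(R)\lesssim R^\gamma$, we see that $\alpha'$ is admissible.

If $\alpha_0\ge s$, we let $\alpha\downarrow\alpha_0$ and obtain $\alpha_0(\alpha_0+s)\le\gamma(\alpha_0-s)$. This means
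\[
\gamma-s\ge\alpha_0+\frac{\gamma s}{\alpha_0}\ge2\sqrt{\gamma s},
\]
so that $s\le(\sqrt2-1)^2\gamma=s_n$, contrary to the hypothesis.

Thus there is an admissible $\alpha<s$, and it remains admissible when $T$ is decreased. For the finite number $\Phi_*=\sup_RR^{-\alpha}\Phi(R)$, inequality \eqref{rec} gives $\Phi_*\le C_\alpha T^{1/2}\Phi_*$. Hence $\Phi_*=0$ for small $T$, and Theorem \ref{main} (1) is proved. \qed

\section{Sharpness of the exponent $s_n$}\label{sharp}

Both constructions proceed in steps $k\ge k_0$, where $k_0$ is large, on the time interval $[0,1]$. Step $k$ introduces a random wave of frequency $N_k$ and amplitude $\Lambda_k\in[N_k^{-n},1]$. Within that step we abbreviate
\[
N=N_k,\quad M=N_{k-1},\quad\Lambda=\Lambda_k,\quad t_k=8^{-k},\quad I_k=[t_k,2t_k],\quad I_k^-=[0,t_k/2].
\]
The numbers $\log N_k$ grow exponentially in $k$, and $N^c\le M\le N^{1-c}$ for some $c>0$.

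We write $A\la B$ for $A\le e^{Ck^2}B$, where $C$ is independent of $k$ and $k_0$. Fixed powers of $\log N$ and of $t_k^{-1}$ are $\la1$, and $e^{Ck^2}=N^{o(1)}$. We write $O(N^{-\infty})$ for a quantity that is $O(N^{-j})$ for every $j$. The symbols $\|\cdot\|_p$ and $\|\cdot\|_{C^s}$ denote the norms of $L^\infty([0,1];L^p)$ and $L^\infty([0,1];C^s)$.

\subsection{Random waves}
Let $W_k$ be independent complex white noises on $\R^{1+n}$, regarded as random tempered distributions. By a \emph{field} we mean a function of $(t,x)$ that is a polynomial in finitely many $W_j$ and $\overline{W_j}$, of degree bounded independently of $k$. Our fields are smooth in $t$ and Schwartz in $x$ for every value of the noises.

We shall fix the values of the noises one after another. The expectation $\E$ is taken over the noises not yet fixed, and $\E'$ is the expectation over $W_k$ alone. For each norm we put
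\[
\nn{y}=(\E\|y\|^2)^{1/2}.
\]
Let $dy$ be the derivative of $y$ with respect to $W_k$ in the directions of $L^2(\R^{1+n})$, and set
\[
[y]=N^{n/2}\,\nn{dy}_{L^2(\R^{1+n})\to L^\infty_tL^2_x}.
\]

We use two standard facts. The first is Borell's inequality \cite[Section 3.2]{dG}: a vector-valued Gaussian polynomial $y$ of degree at most $d$ satisfies
\begin{equation}\label{borell}
(\E\|y\|^p)^{1/p}\le C_d\,p^{d/2}\nn{y},\qquad p\ge2.
\end{equation}
By H\"older's inequality, deterministic product estimates therefore hold also for $\nn{\cdot}$, up to constants. For example,
\[
[yy']\lesssim[y]\,\nn{y'}_\infty+\nn{y}_\infty[y'].
\]
The second is the Gaussian Poincar\'e inequality \cite[Chapter 5]{Bog}: a scalar polynomial $Y$ satisfies $\E'|Y-\E'Y|^2\lesssim\E'\|dY\|^2$. These facts give the following lemma, which is proved in the Appendix.

\begin{lem}\label{flat}
Let $y$ be a field of bandwidth at most $N^2$ with $\nn{y}_2+\nn{\partial_ty}_2\le N^C$, and put $\sigma=(\E|y|^2)^{1/2}$.
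\begin{enumerate}
\item For an interval $I\subset[0,1]$ and $p\in\{2,4,\infty\}$,
\[
\nn{y}_{L^\infty(I;L^p)}\la\|\sigma\|_{L^\infty(I;L^p)}+O(N^{-\infty}).
\]
For $p=2$, one may replace $\R^n$ by any measurable subset.
\item If $\E'y=0$ and $y$ has bandwidth $\la N$, then $\nn{y}_\infty\la[y]+O(N^{-\infty})$.
\end{enumerate}
\end{lem}

We apply this lemma only to free waves and to Duhamel integrals of fields of polynomial size. For these the crude hypothesis on $y$ and $\partial_ty$ follows from the equation.

We next define the waves. Fix a real Schwartz function $\psi$ whose Fourier transform equals $1$ near $0$ and is supported in the unit ball. Fix $\chi_0\in C_0^\infty(B(0,5))$ equal to $1$ on $B(0,4)$, and $\zeta\in C_0^\infty((3/4,3))$ equal to $1$ on $[1,2]$, both with values in $[0,1]$. Put
\[
\zeta_k(t)=\zeta(t/t_k),\qquad\chi=\psi*\chi_0(\cdot/M).
\]
Then $\chi$ has bandwidth at most $1$, and
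\begin{equation}\label{chi}
|\partial^\alpha\chi(x)|\le C_{\alpha,j}M^{-|\alpha|}\langle x/M\rangle^{-j},\qquad
|\chi(x)-\chi_0(x/M)|\le C_j(M+|x|)^{-j}.
\end{equation}
Let $q-1$ be a real field that does not depend on $W_k$, with $\nn{q}_\infty\lesssim1$. Define
\begin{equation}\label{wave}
Z_k(t)=\Lambda\Big(\frac NM\Big)^{1/2}\int K_{t-t'}*(\zeta_k\chi qW_k)(t')\,dt',\qquad
z_k=Z_k+\beta(D)\overline{Z_k}.
\end{equation}
Both have spectrum in $\{N/2\le|\xi|\le2N\}$. We have $(i\partial_t-\omega(D))Z_k=0$, so $Lz_k=0$ by \eqref{bog}.

\begin{lem}\label{gas}
Let $n\ge2$, and let $z$ be $Z_k$ or $z_k$.
\begin{enumerate}
\item $\E'|z(t,x)|^2\lesssim\Lambda^2\|q\|_\infty^2\langle x/M\rangle^{1-n}$.
\item $\nn{z}_\infty+[z]\la\Lambda$ and $\nn{z}_2\la\Lambda(M/N)^\gamma N^{n/2}$. If $n\ge3$, then $\nn{z}_4^2\la\Lambda^2M^{n/2}$.
\item $\nn{z}_{L^\infty(I_k^-\times\R^n)}\la\Lambda(M/N)^\gamma$ and $\nn{z}_{L^\infty(I_k^-;L^2(|x|\ge N))}=O(N^{-\infty})$.
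\item If $q=1$, then $\rho=\E|z|^2$ satisfies $|\partial_x^\alpha\rho|\le C_\alpha\Lambda^2M^{-|\alpha|}$, and $\rho\gtrsim\Lambda^2$ on $I_k\times B(0,3M)$.
\end{enumerate}
\end{lem}

\begin{proof}
We treat $Z_k$. The upper bounds for $\beta(D)Z_k$ are proved in the same way, and $\E'|z_k|^2=\E'|Z_k|^2+\E'|\beta(D)Z_k|^2$. The starting point is
\begin{equation}\label{var}
\E'|Z_k(t)|^2=\Lambda^2\frac NM\int|K_{t-t'}|^2*(\zeta_k\chi q)^2(t')\,dt'.
\end{equation}
With $r=N|t-t'|/M$, estimates \eqref{k1} and \eqref{chi} give
\[
|K_{t-t'}|^2*\chi^2(x)\lesssim(1+r)^{-n}\Big(1+\frac{|x|}{M(1+r)}\Big)^{-2n}.
\]
Integration in $r$ proves (1). If $t\in I_k^-$, only $r\ge Nt_k/(4M)$ contributes, so the variance is $\la\Lambda^2\|q\|_\infty^2(M/N)^{n-1}$. If in addition $|x|\ge N$, then \eqref{k2} and \eqref{chi} bound it by $C_j\|q\|_\infty^2|x|^{-j}$. The integral of \eqref{var} over $\R^n$ is $\lesssim\Lambda^2\|q\|_\infty^2NM^{n-1}$. Lemma \ref{flat} (1) now gives (2) and (3), except for the bound on $[z]$.

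For that bound, apply the dual of \eqref{kato} on the balls $B(0,2^lM)$ and sum in $l$ using \eqref{chi}. This gives $\|dZ_k\|\lesssim\Lambda N^{-n/2}\|q\|_\infty$.

The derivative bounds in (4) follow by differentiating $\chi^2$ in \eqref{var}. For the lower bound, keep only the $t'\in I_k$ with $|t-t'|\le cM/N$. By \eqref{k1}, at least half of the mass of $|K_{t-t'}|^2$ then lies in $B(0,M)$, and $\chi\ge1/2$ on $B(0,4M)$.
\end{proof}

Finally, let $Uy=Ay+B\bar y$ with deterministic, uniformly bounded coefficients, and put
\[
\cG_U=\sum_{j=0}^{\ell}(\cI U)^j\cI,\qquad\ell=\lceil\log N\rceil.
\]
By time ordering, the $j$-th term has norm at most $C^{j+1}/j!$ on $L^\infty_tL^2_x$. Hence $\cG_U$ is uniformly bounded on that space, and
\begin{equation}\label{dyson}
(L-U)\cG_U=1-(U\cI)^{\ell+1}=1+O(N^{-\infty})
\end{equation}
in operator norm. The same holds on $L^\infty_tB^s_{2,\infty}$ if $A$ and $B$ are uniformly bounded in $C^s$. The operator $\cG_U$ increases bandwidth by at most $\ell$ times that of $A$ and $B$.

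\subsection{Case of a potential}
We prove Theorem \ref{main} (2). It suffices to take $s=s_n$. Let $\mu=0$, $q=1$, and
\[
\theta=1+\frac1{\sqrt2},\qquad N_k=\exp(\theta^k\sqrt k),\qquad\Lambda_k=e^{-k^3}N_k^{-s}.
\]
Since $\gamma=2s\theta^2$ and $s+\gamma=4s\theta$,
\[
\log\big(N_{k+1}^{2s}N_k^{-s-\gamma}N_{k-1}^{\gamma}\big)
=2s\theta^{k+1}\big(\sqrt{k+1}-2\sqrt k+\sqrt{k-1}\big)\le-c\,\theta^kk^{-3/2}.
\]
Thus, for large $k$,
\begin{equation}\label{gain}
\Lambda_k(M/N)^\gamma\le e^{-k^3}\Lambda_{k+1}^2.
\end{equation}
Let $\kappa_k(t)$ be smooth, equal to $0$ before $I_{k+1}$ and to $1$ after $I_{k+1}$, with $|\kappa_k'|\lesssim t_k^{-1}$. Put $f_k=i\kappa_k'z_k$, so that $L(\kappa_kz_k)=f_k$.

In step $k$ we fix the value of $W_k$ and choose a potential $V_k$ of bandwidth at most $3N$, supported in $I_k\times\R^n$. Set $U_k=\sum_{k_0\le j\le k}V_j$, and let $w_k$ be the $L^2$ solution of
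\[
Lw_k=U_kw_k+f_k,\qquad w_k(0)=0.
\]
With $w_{k_0-1}=0$, we shall arrange that
\begin{align}
&\|V_k\|_\infty+\|w_k-w_{k-1}\|_\infty\la\Lambda_k,\qquad
\|V_k\|_{C^s}+\|w_k-w_{k-1}\|_{C^s}\la e^{-k^3},\label{L1}\\
&\|z_k\|_{L^\infty(I_{k+1}\times\R^n)}+\|f_k\|_\infty\le\Lambda_{k+1}^2,\qquad
\|f_k\|_{L^\infty_tL^2(|x|\ge N)}\le N_{k+1}^{-2n}.\label{L2}
\end{align}
Then $U_k\to V$ and $w_k\to w$ in $C([0,1];C^s)$, and $f_k\to0$ uniformly. Hence $Lw=Vw$ and $w(0)=0$.

In the first step we take $V_{k_0}=0$, so that $w_{k_0}=\kappa_{k_0}z_{k_0}$. By Lemma \ref{gas} (4), the Gaussian variable $z_{k_0}(t_{k_0},0)$ has modulus $\gtrsim\Lambda_{k_0}$ with probability at least $1/2$. By Lemma \ref{gas}, \eqref{gain} and Chebyshev's inequality, \eqref{L1} and \eqref{L2} hold with probability at least $3/4$. We choose $W_{k_0}$ in both events. Then \eqref{L1} gives $w(t_{k_0},0)\ne0$. It remains to carry out the later steps.

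\medskip
\emph{The potential $V_k$.}
Let $\rho=\E|z_k|^2$. For $t\in I_k$ put
\[
g(t)=\psi*\frac{\chi_0(2\,\cdot/M)}{\rho(t)},\qquad V_k=g\,\overline{z_k}\,f_{k-1}.
\]
By Lemma \ref{gas} (4), we have $|g|\lesssim\Lambda^{-2}$ and $|g\rho|\lesssim1$ everywhere, and $g\rho=1+O(N^{-\infty})$ on $B(0,M)$. Together with \eqref{L2} for $k-1$, this shows that $\|gf_{k-1}\|_\infty\lesssim1$ and
\begin{equation}\label{Vk}
\nn{V_k}_\infty+[V_k]\la\Lambda,\qquad\nn{V_k}_2\le N^n,\qquad
\|\E(V_kz_k)-f_{k-1}\|_2\lesssim N^{-2n}.
\end{equation}

\emph{The correction.}
The function $y=w_k-w_{k-1}-\kappa_kz_k$ satisfies $y(0)=0$ and
\[
(L-U_k)y=G+\big(\E(V_kz_k)-f_{k-1}\big),
\]
where
\[
G=U_{k-1}z_k+V_kw_{k-1}+\big(V_kz_k-\E(V_kz_k)\big).
\]
The potential $U_{k-1}$ satisfies $\|U_{k-1}\|_\infty\le1$ and vanishes up to the end of $I_k$. Hence $w_{k-1}=\kappa_{k-1}z_{k-1}$ on $I_k$, where it is bounded by $1$ and has bandwidth at most $2M$. Let $\cG=\cG_{U_{k-1}}$, and define
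\[
y^0=\cG G,\qquad y^{j+1}=\cG(V_ky^j).
\]

Each $y^j$ has mean zero. This is clear for $j=0$. For $j\ge1$, the term $U_{k-1}z_k$ does not contribute, because it is supported after $I_k$. Under the symmetry $W_k\mapsto e^{i\alpha}W_k$, the two remaining contributions to $y^j$ are multiplied by $e^{-i(j+1)\alpha}$ and $e^{-ij\alpha}$, so their means vanish.

By Lemma \ref{flat} (2), the product rule and induction on $j$, we obtain for each fixed $j$
\[
\nn{y^j}_\infty+[y^j]\la\Lambda^{j+1},\qquad\nn{y^j}_2\la\Lambda^jN^n.
\]
Fix $j_1$ with $sj_1\ge4n$, and put $y^*=y-\sum_{j\le j_1}y^j$. By \eqref{dyson},
\[
(L-U_k)y^*=V_ky^{j_1}+\big(\E(V_kz_k)-f_{k-1}\big)+O(N^{-\infty}).
\]
The right side has bandwidth $\la N$, and its norm $\nn{\cdot}_2$ is $\lesssim N^{-2n}$.

By Chebyshev's inequality, we can fix $W_k$ so that these finitely many bounds, together with those of Lemma \ref{gas} (2), (3) and \eqref{Vk}, hold up to a constant factor. In particular $\|U_k\|_\infty\le1$. Expand $y^*$ in the full Dyson series for $U_k$. Its $j$-th term has bandwidth $\la(j+1)N$ and $L^2$ norm $\lesssim N^{-2n}/j!$. Bernstein's inequality gives $\|y^*\|_{C^s}\la N^{s-3n/2}\le\Lambda$.

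The other terms of $w_k-w_{k-1}$, and $V_k$ itself, have size $\la\Lambda$ and bandwidth $\la N$. This proves \eqref{L1}. Finally, \eqref{L2} follows from Lemma \ref{gas} (3) and \eqref{gain}. Theorem \ref{main} (2) is proved. \qed

\subsection{Case of the cubic equation}
We now prove Theorem \ref{cubic}. The substitution $u=e^{-i\mu t}(1+v)$ turns \eqref{nls} into $\cR(v)=0$, where
\[
\cR(v)=Lv-\cN(v),\qquad\cN(v)=Q(v,v)+\cT(v,v,v).
\]
Here $Q$ and $\cT$ are the symmetric real-multilinear forms with $Q(v,v)=\mu(v^2+2|v|^2)$ and $\cT(v,v,v)=\mu|v|^2v$. We seek a nonzero solution with $v(0)=0$.

The potential can no longer be chosen freely. Instead, we modulate $z_k$ so that the mean of $Q(z_k,z_k)$ generates $z_{k-1}$.

\medskip
\emph{Parameters.}
Let $s=s_n-5/6$ and $\theta=(n+2s)/(8s)$. Then $\theta>4/3$. The inequality
\begin{equation}\label{par0}
s(2\theta-1)+2<\gamma(1-1/\theta)
\end{equation}
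is equivalent to $s^2-(3n+1)s+n(n-10)/4>0$. The smaller root of this polynomial is
\[
\frac{3n+1-\sqrt{8n^2+16n+1}}2>\frac{3n+1-2\sqrt2\,(n+1)}2=s_n-2(\sqrt2-1)>s,
\]
so \eqref{par0} holds. Choose $0<\eps<s/4$ so small that $a=s+\eps$ satisfies
\[
a(2\theta-1)+2+\eps\theta<\gamma(1-1/\theta).
\]
Put
\[
N_k=\exp(\theta^k),\qquad\Lambda_k=N_k^{-a},\qquad N_+=N_{k+1},\qquad\Lambda_+=\Lambda_{k+1}.
\]
Then, for some $c>0$,
\begin{equation}\label{par}
\Lambda(M/N)^\gamma\le N^{-c}\Lambda_+^2N_+^{-\eps}N^{-2},\qquad
M^s\Lambda^4M^{n/2}=N^{-4\eps},\qquad\Lambda^2M^{n/2}\ge1.
\end{equation}
Fix an integer $J\ge2$ with $n\theta^{-J}/2\le\eps$, and let $X=L^\infty([0,1];B^s_{2,\infty})$.

\medskip
\emph{The induction.}
We start from $v_{k_0-1}=Z_{k_0-1}=0$. Step $k$ produces the wave \eqref{wave} and a field $v_k=v_{k-1}+d_k$ with $v_k(0)=z_k(0)$. These depend only on the $W_j$ with $j\le k$, and satisfy
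\begin{align}
&\nn{d_k}_{C^s}\le N^{-3\eps/4},\qquad\nn{\cR(v_k)}_X\le N_+^{-4\eps},\label{E1}\\
&\nn{v_k}_2+\nn{Z_k}_2\le\Lambda_+^2N^{n/2},\label{E2}\\
&\nn{Z_k}_{L^\infty(I_k^-\times\R^n)}\le\Lambda_+^2N_+^{-\eps}N^{-2},\qquad
\nn{Z_k}_{L^\infty(I_k^-;L^2(|x|\ge N))}\le N_+^{-2n}.\label{E3}
\end{align}
At the end of step $k$ we fix the value of $W_{k-J+1}$, provided that $k-J+1\ge k_0$. Thus, during step $k$, only the $W_j$ with $k-J<j\le k$ are random.

At each such choice, $O(J)$ of the above estimates still involve random quantities. By Chebyshev's inequality, with probability at least $3/4$ none of them worsens by more than a factor $C(J)$. Each estimate passes through at most $J$ choices. It is therefore enough to prove \eqref{E1}--\eqref{E3} in step $k$ with an additional factor $N^{-c}$ on the right. They then persist, and eventually hold deterministically.

It follows that $v_k$ converges in $C([0,1];C^s)$ to a solution $v$ of $\cR(v)=0$ with $v(0)=0$. We check at the end that $v\ne0$.

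\medskip
\emph{Degrees and bandwidths.}
Let $y$ be a field. Evaluate $y(t,x+x')$ after replacing $W_i$ by its translate $W_i(t,\cdot-x')$ for all $i>j$. Let $\lambda_j(y)$ be the bandwidth of the resulting function of $x'$, maximized over $t$, $x$ and the values of the noises. The following properties follow from the definition and the translation invariance of white noise.
\begin{enumerate}
\item[(a)] $\lambda_j$ is subadditive under products. It is not increased by linear combinations, conjugation, Fourier multipliers, integration in time, $\E'$, or by fixing $W_i$ with $i\le j$.
\item[(b)] If $y$ does not depend on the $W_i$ with $i>j$, then $\lambda_j(y)$ is its ordinary bandwidth.
\item[(c)] $\lambda_j(Z_k)\le1+\lambda_j(q)$ for $j<k$, and $\lambda_j(Z_k)\le2N$ for $j\ge k$.
\item[(d)] If all $W_i$ with $i\le j$ are fixed, then $\E|y(t,\cdot)|^2$ has bandwidth at most $2\lambda_j(y)$.
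\end{enumerate}

Step $k$ will consist of a bounded number of the operations in (a), of products, and of applications of one operator $\cG_U$ with deterministic coefficients. It therefore multiplies the degree in each earlier random noise by at most a constant. Since a noise stays random for only $J$ steps, all degrees are bounded.

The step also multiplies the largest ratio $\lambda_j/N_j$, $j\ge k-J$, by at most $C\log N$. Since $\prod_{i\le k}C\log N_i\la1$, every field in step $k$ satisfies
\begin{equation}\label{band}
\lambda_j\la N_j\qquad(j\ge k-J).
\end{equation}
In particular, these fields have bandwidth $\la N$, and those that do not depend on $W_k$ have bandwidth $\la M$.

Property (d) allows us to convert $L^2$ bounds into uniform bounds at little cost. For a Duhamel integral $e$ in step $k$, Bernstein's inequality for $\E|\Delta_Re|^2$, together with (d) and \eqref{band}, gives
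\[
\sup_x\E|\Delta_Re(t,x)|^2\la N_{k-J}^n\,\E\|\Delta_Re(t)\|_{L^2}^2,
\]
and the same holds for $P_1e$. There are $O(\log N)$ dyadic blocks, and $N_{k-J}^{n/2}\le N^\eps$. Lemma \ref{flat} (1) thus yields
\begin{equation}\label{improve}
\nn{e}_{C^s}\la N^\eps\nn{e}_X+O(N^{-\infty}).
\end{equation}

Step $k$ begins with the choice of the modulation $q$.

\begin{prop}\label{convert}
Assume \eqref{E2} and \eqref{E3} for $k-1$. There is a real $q$ with $\nn{q}_\infty\lesssim1$ such that
\[
m=\cI\,\E'Q(z_k,z_k)-z_{k-1}
\]
satisfies $\nn{m}_\infty\la\Lambda^2$ and $\nn{m}_2\la\Lambda^2M^{n/2}$. It is a polynomial of bounded degree in a time-dependent Fourier multiplier of $Z_{k-1}$ and its conjugate.
\end{prop}

\begin{proof}
The $L^2$ bound holds for every $q$ with $\nn{q}_\infty\lesssim1$, by Lemma \ref{gas} (1) and \eqref{E2}. We prove the uniform bound.

\emph{The response to a modulation.}
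We have $\E'z_k^2=2\E'\big(Z_k\overline{\beta(D)Z_k}\big)$. As in \eqref{var}, it follows that
\begin{equation}\label{mean}
\E'Q(z_k,z_k)(t)=\Lambda^2\frac NM\int\cK(t-t',D)(\zeta_k\chi q)^2(t')\,dt',
\end{equation}
where $\cK$ is the bounded symbol
\begin{align*}
\cK(\tau,\eta)=\frac{2\mu}{(2\pi)^n}\int &e^{-i\tau(\omega(N\xi+\eta)-\omega(N\xi))}\phi(\xi+\eta/N)\phi(\xi)\\
&\times\big\{1+\beta(N\xi)+\beta(N\xi+\eta)\beta(N\xi)\big\}\,d\xi.
\end{align*}
Put
\[
\cK_1(\tau,\eta)=\frac{\cK(\tau,\eta)+\beta(\eta)\overline{\cK(\tau,-\eta)}}{1-\beta(\eta)^2},\qquad
\cA(\eta)=NM\int_\R e^{i\tau\omega(\eta)}\cK_1(\tau,\eta)\,d\tau.
\]
For $1/3\le|\eta|\le3$, the phase $(NM)^{-1}(\omega(N\xi+M\eta)-\omega(N\xi))$ tends to $2\xi\cdot\eta$ in $C^\infty$ as $k\to\infty$. Integration by parts in $\xi$ therefore gives
\begin{equation}\label{mix}
\big|\partial_\eta^\alpha\big\{e^{\pm i\tau\omega(M\eta)}\cK_1(\tau,M\eta)\big\}\big|\le C_{\alpha,j}(1+NM|\tau|)^{-j}.
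\end{equation}
After rescaling $\tau$ by $NM$, dominated convergence shows that, uniformly on this annulus,
\[
\cA(M\eta)\longrightarrow\frac{2\mu}{(2\pi)^n}\int_\R\int e^{-2i\tau\xi\cdot\eta}\phi(\xi)^2\,d\xi\,d\tau=\frac{c\mu}{|\eta|},\qquad c>0.
\]
Hence $1/\cA(M\eta)$ has uniformly bounded derivatives of all orders there. On functions with spectrum in $\{M/2\le|\eta|\le2M\}$, the operator $\cA(D)^{-1}$ is thus convolution with $M^n\Psi(M\,\cdot)$, where $\Psi$ ranges over a bounded set of Schwartz functions.

\emph{The choice of $q$.}
Take a real $\vartheta\in C_0^\infty(I_k)$ with integral $1$ and $|\vartheta^{(j)}|\le C_jt_k^{-j-1}$. Set
\[
\Pi=i\Lambda^{-2}M^2\cA(D)^{-1}Z_{k-1},\qquad h=\vartheta(t)(\Pi+\overline\Pi).
\]
Since $I_k\subset I_{k-1}^-$, estimate \eqref{E3} gives $\nn{h}_\infty\la N^{-\eps}$. Let $q$ be the Taylor polynomial of $\sqrt{1+h}$ of a fixed degree $j_1\ge4n/\eps$. Then $\nn{q}_\infty\lesssim1$, and
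\[
(\zeta_k\chi q)^2=\zeta_k^2\chi^2+h+r,\qquad r=(\chi^2-1)h+\chi^2(q^2-1-h).
\]
We treat the contributions of the three terms to \eqref{mean} separately.

The term $\zeta_k^2\chi^2$ gives the mean for $q=1$. This is $O(\Lambda^2)$ by Lemma \ref{gas} (1), and has bandwidth at most $2$. On such functions $S(t)$ is bounded in $L^\infty$, so the Duhamel integral is $O(\Lambda^2)$.

By \eqref{chi}, the second estimate in \eqref{E3}, and the choice of $j_1$, we have $\nn{r}_2\la\Lambda^{-2}M^2N^{-2n}$. The Duhamel integral of its contribution has $\nn{\cdot}_2\lesssim N^{-n}$ and bandwidth $\lesssim M$. Its uniform norm is therefore $\lesssim N^{-n/2}\le\Lambda^2$.

\emph{The main term.}
Let $G$ be the contribution of $h$ to \eqref{mean}. By \eqref{bog}, $\cI G=Y+\beta(D)\bar Y$, where $Y(0)=0$ and
\[
(i\partial_t-\omega(D))Y=\Lambda^2\frac NM\int\cK_1(t-t',D)h(t')\,dt'.
\]
Here we used that $h$ is real. Since $\Pi(t')=e^{-i(t'-t)\omega(D)}\Pi(t)$, Duhamel's formula becomes
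\[
Y(t)=-i\Lambda^2\frac NM\int e^{i\tau\omega(D)}\cK_1(\tau,D)\int_{-\tau}^{t-\tau}\vartheta(t')\big\{\Pi(t)+e^{2i(t'-t)\omega(D)}\overline{\Pi(t)}\big\}\,dt'\,d\tau.
\]
By \eqref{mix}, the range $|\tau|\ge t_k$ contributes $O(N^{-\infty})$ in $L^2$, and hence in $L^\infty$. For $|\tau|<t_k$, the lower limit $-\tau$ may be replaced by $-\infty$. Repeated integration by parts gives, for $\omega\approx M^2$,
\[
\int_{-\infty}^{t-\tau}\vartheta(t')e^{2i(t'-t)\omega}\,dt'
=e^{-2i\tau\omega}\sum_{j<l}\frac{(-1)^j\vartheta^{(j)}(t-\tau)}{(2i\omega)^{j+1}}+O\big((M^2t_k)^{-l}\big).
\]
If $t\ge3t_k$, the boundary terms vanish and the inner integral of $\vartheta$ equals $1$. The definitions of $\cA$ and $\Pi$ then give $Y(t)=Z_{k-1}(t)+O(N^{-\infty})$.

If $t\le3t_k$, the same formulas and \eqref{mix} express $Y(t)$, up to $O(N^{-\infty})$, as a sum of convolutions of $Z_{k-1}(t)$ and $\overline{Z_{k-1}(t)}$ with kernels bounded in $L^1$. Since $[0,3t_k]\subset I_{k-1}^-$, both $Y$ and $Z_{k-1}$ are $O(\Lambda^2)$ on this interval, by \eqref{E3}. In both cases $\nn{\cI G-z_{k-1}}_\infty\lesssim\Lambda^2$, which completes the proof.
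\end{proof}

With this choice of $q$, estimate \eqref{E3} for $k$ follows from Lemma \ref{gas} (3) and \eqref{par}, with a factor $N^{-c}$ to spare. It remains to define $v_k$ and to prove \eqref{E1} and \eqref{E2}.

\medskip
\emph{The linearized equation.}
Put $b=v_{k-1}+m$. This field does not depend on $W_k$, and
\[
b(0)=0,\qquad\nn{b}_{C^s}\lesssim1,\qquad\nn{b}_2\la\Lambda^2M^{n/2},\qquad\nn{m}_{C^s}\la N^{-s}.
\]
We expand
\[
\cN(b+y)=\cN(b)+Uy+Q_b(y,y)+\cT(y,y,y),
\]
where $U=\cN'(b)$ and $Q_b=Q+3\cT(b,\cdot,\cdot)$. The field $b^\circ=\sum_{i\le k-J}d_i$ is deterministic, and $\|b^\circ\|_{C^s}\le1$. By \eqref{E1}, $\nn{b-b^\circ}_{C^s}\lesssim N^{-c}$ for some $c>0$ depending on $\eps$, $\theta$ and $J$. Let $U^\circ=\cN'(b^\circ)$, and define
\[
\cG=\sum_{j=0}^{j_0}\big\{\cG_{U^\circ}(U-U^\circ)\big\}^j\cG_{U^\circ},\qquad(L-U)\cG=1+\cE.
\]
By \eqref{dyson} and \eqref{borell}, we can fix $j_0$, independently of $k$, so that the following holds on both $L^\infty_tL^2_x$ and $X$. The operator norm of $\cG$ has bounded moments of every order, and the operator norm of $\cE$ is $O(N^{-4n})$ in every $L^p$ of the probability space, $p<\infty$. Neither operator depends on $W_k$.

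\medskip
\emph{The fluctuations.}
Define recursively
\[
y_1=z_k+\cG(Uz_k),\qquad y_j=\cG(G_j-\E'G_j)\quad(j=2,3,4),
\]
where, with all indices $i_l$ in $\{1,2,3,4\}$,
\[
G_j=\sum_{i_1+i_2=j}Q_b(y_{i_1},y_{i_2})+\sum_{i_1+i_2+i_3=j}\cT(y_{i_1},y_{i_2},y_{i_3}),\qquad2\le j\le12.
\]
Each $y_j$ has $\E'y_j=0$, and $G_j$ has parity $(-1)^j$ in $W_k$. In particular $\E'G_3=0$. Lemma \ref{gas} (2), Lemma \ref{flat} (2) and the product rule give, by induction on $j$,
\begin{equation}\label{yinf}
\nn{y_j}_\infty+[y_j]\la\Lambda^j\qquad(1\le j\le4).
\end{equation}
We also claim that
\begin{equation}\label{ytwo}
\nn{y_1-z_k}_2\la\Lambda^3M^{n/2},\qquad\nn{G_j}_2\la\Lambda^jM^{n/2}\qquad(2\le j\le12).
\end{equation}
The first bound follows from $\nn{b}_2\la\Lambda^2M^{n/2}$ and $\nn{z_k}_\infty\la\Lambda$. Together with the $L^4$ bound of Lemma \ref{gas} (2), it gives $\nn{y_1^2}_2\la\Lambda^2M^{n/2}$. Every monomial in $G_j$ contains either two factors $y_1$, or a factor $y_i$ with $2\le i<j$. We estimate that part in $L^2$, using $\nn{y_i}_2\lesssim\nn{G_i}_2$ in the second case, and the remaining factors by \eqref{yinf}. This proves \eqref{ytwo} by induction.

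Let $y=y_1+\dots+y_4$. Then $y(0)=z_k(0)$ and $\nn{y}_{C^s}\la N^s\Lambda=N^{-\eps}$. Since $Lm=\E'Q(z_k,z_k)$,
\begin{align*}
\cR(b+y)={}&\cR(v_{k-1})+\big\{\cN(v_{k-1})-\cN(b)\big\}+\E'\big\{Q(z_k,z_k)-G_2\big\}-\E'G_4\\
&-\sum_{j=5}^{12}G_j+\cE\Big\{Uz_k+\sum_{j=2}^4(G_j-\E'G_j)\Big\}.
\end{align*}
By \eqref{E2}, Proposition \ref{convert}, \eqref{yinf} and \eqref{ytwo}, the second, third and fourth terms on the right have $\nn{\cdot}_2\la\Lambda^4M^{n/2}$. They do not depend on $W_k$, so they have bandwidth $\la M$ by \eqref{band}. Their norms in $X$ are therefore $\la M^s\Lambda^4M^{n/2}=N^{-4\eps}$.

The sum over $j\ge5$ has norm $\la N^s\Lambda^5M^{n/2}\le N^{-4\eps}$ in $X$, and the term with $\cE$ is smaller. Using \eqref{E1} for the first term, we conclude that
\begin{equation}\label{res}
\nn{\cR(b+y)}_X\la N^{-4\eps}.
\end{equation}

\emph{The final correction.}
Put $v^0=b+y$ and $v^{i+1}=v^i+e^i$, where $e^i=-\cG\cR(v^i)$. Then
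\[
\cR(v^{i+1})=-\cE\cR(v^i)-\int_0^1\big\{\cN'(v^i+\tau e^i)-\cN'(b)\big\}e^i\,d\tau.
\]
Suppose that $\nn{\cR(v^i)}_X\la N^{-(4+i)\eps}$ and $\nn{v^i-b}_{C^s}\la N^{-\eps}$. This holds for $i=0$ by \eqref{res}. Then $\nn{e^i}_X\la N^{-(4+i)\eps}$, and \eqref{improve} gives $\nn{e^i}_{C^s}\la N^{-3\eps}$. The coefficients of the operator in braces are thus $\la N^{-\eps}$ in $C^s$, and both assumptions follow for $i+1$.

We take $v_k=v^{i_0}$, where $i_0=\lceil4\theta\rceil$. Then $v_k(0)=z_k(0)$, and
\[
\nn{d_k}_{C^s}\la N^{-\eps},\qquad\nn{\cR(v_k)}_X\la N^{-4\eps}N_+^{-4\eps},\qquad
\nn{v_k}_2+\nn{Z_k}_2\la\Lambda(M/N)^\gamma N^{n/2}.
\]
For the last bound we used Lemma \ref{gas} (2), \eqref{ytwo}, and $1\le\Lambda^2M^{n/2}\le\Lambda(M/N)^\gamma N^{n/2}$. By \eqref{par}, these bounds give \eqref{E1} and \eqref{E2} with a factor $N^{-c}$ to spare. The induction is complete.

\medskip
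\emph{The solution is nonzero.}
In the first step $k=k_0$ we have $q=1$ and $b=m$. Hence $[y_1-z_k]\la\Lambda^3$, and Lemma \ref{flat} (2) gives $\nn{y-z_k}_{C^s}\la N^s\Lambda^2\le N^{-s}$. Together with the bounds for $m$ and $e^i$, this shows that
\[
\nn{d_{k_0}-z_{k_0}}_{C^s}\la N_{k_0}^{-3\eps}.
\]
We add this to the estimates preserved when $W_{k_0}$ is fixed. By Lemma \ref{gas} (4) and the spectral support of $z_{k_0}$, we have $\|z_{k_0}\|_{C^s}\gtrsim N_{k_0}^{-\eps}$ with probability at least $1/2$. So we may require this as well. Since $3\theta/4>1$,
\[
\|v\|_{C^s}\ge cN_{k_0}^{-\eps}-N_{k_0}^{-2\eps}-\sum_{k>k_0}N_k^{-3\eps/4}>0
\]
for large $k_0$. This proves Theorem \ref{cubic}. \qed

\section*{Appendix}

Here we prove Lemma \ref{flat}. Let $d$ be the degree of $y$. Fix $j$, and put
\[
A=\|\sigma\|_{L^\infty(I;L^p)}+N^{-j},\qquad r=\log N.
\]

First let $t\in I$ be fixed. If $p<\infty$, the scalar case of \eqref{borell} gives $\E\|y(t)\|_{L^p}^p\lesssim A^p$, also on any measurable subset of $\R^n$. If $p=\infty$, it gives
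\[
\E\|y(t)\|_{L^r}^r\le(Cr^{d/2})^r\int\sigma(t,x)^r\,dx\le(Cr^{d/2})^rA^{r-2}N^{2C}.
\]
Bernstein's inequality yields $\|y(t)\|_{L^\infty}\lesssim N^{2n/r}\|y(t)\|_{L^r}$. Since $N^{1/r}=e$ and $A^{-2/r}\le e^{2j}$, in all cases we obtain $\nn{y(t)}_{L^p}\la A$.

Next take an $N^{-j'}$-net in $I$, with $j'$ large. By \eqref{borell} with exponent $r$, passing to the maximum of $\|y(t)\|_{L^p}$ over the net costs only a factor $CN^{j'/r}r^{d/2}\la1$. Between the points of the net, the bound for $\partial_ty$ and Bernstein's inequality give an error of at most $N^{-j}$ in mean square. This proves (1).

For (2), let $\lambda\la N$ be the bandwidth of $y$. Every directional derivative of $y$ with respect to $W_k$ has bandwidth at most $\lambda$. The Poincar\'e and Bernstein inequalities therefore give
\[
\E'|y(t,x)|^2\lesssim\lambda^n\,\E'\|dy\|^2_{L^2(\R^{1+n})\to L^\infty_tL^2_x}.
\]
Thus $\sigma\la[y]$, and (2) follows from (1). \qed

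\end{document}
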